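\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{Thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\renewcommand{\thecorx}{\Alph{corx}}

\begin{document}

\title[Movable singularities, correspondences and Anosov flows]{Movable singularities, invariant correspondences and $\omega$-categoricity of compact mixing Anosov flows of dimension $3$}
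\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jaoui proved that a real algebraic vector field of dimension three which defines a compact mixing Anosov flow is generically disintegrated: all algebraic relations among its generic solutions come from relations between pairs.

Under the same hypotheses, we prove that there are only finitely many such relations. After passing to one finite quotient of the equation, distinct generic solutions are algebraically independent. The proof uses the singularities of the solutions in complex time to construct a K\"ahler metric which is invariant under all the relations.
\end{abstract}

\maketitle

Zilber's trichotomy gives no description of the disintegrated minimal types of the theory $\mathbf{DCF}_0$ of differentially closed fields. The relations among realizations of such a type are binary, but there may be infinitely many of them. Lascar asked whether this actually happens. It does not happen in order one, by a theorem of Hrushovski (see \cite{FM}), nor for the generic Painlev\'e equations \cite{NP}. In order three it does: Freitag and Scanlon \cite{FS} showed that the equation of the $j$-function is disintegrated and carries all the Hecke correspondences, and Casale, Freitag and Nagloo \cite{CFN} extended this to other arithmetic Fuchsian groups.

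This article answers the question for the equations of order three given by compact mixing Anosov flows. \\

\textbf{Disintegration and $\omega$-categoricity.} Let $(X,v)$ be an absolutely irreducible variety with a vector field, defined over $\R$. A \textit{generic solution} is a solution in a differential field extension of $(\C,0)$ which lies in no proper subvariety defined over $\C$. A \textit{rational factor} is a dominant rational map to another variety with a vector field, compatible with the two fields.

Let $\mathcal I_n^{gen}(X,v)$ be the set of irreducible closed invariant subvarieties of $(X,v)^n_\C$ which dominate every factor. Its elements are the loci of the $n$-tuples of generic solutions. The generic type of $(X,v)$ is \textit{$\omega$-categorical} if $\mathcal I_n^{gen}(X,v)$ is finite for every $n$.

Building on \cite{J1,J2}, Jaoui proved in \cite{J3} that a compact mixing Anosov flow of dimension three is generically disintegrated. This reduces the study of $\mathcal I_n^{gen}$ to that of $\mathcal I_2^{gen}$, and leaves the latter set undetermined. Our main result describes it, with no additional hypothesis.

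\begin{thmx}\label{A}
Let $X$ be an absolutely irreducible real variety of dimension $3$ with a vector field $v$. Suppose that $X(\R)$ has a non-empty compact connected component $M$, contained in the regular locus, on which the flow of $v$ is a mixing Anosov flow.

Then there is a generically finite rational factor $q:(X,v)\dashrightarrow(X_1,v_1)$, defined over $\R$, such that all generic solutions $a_1,\dots,a_n$ of $(X,v)$ satisfy
$$\operatorname{trdeg}_\C\C(a_1,\dots,a_n)=3\cdot\#\{q(a_1),\dots,q(a_n)\}.$$
In particular, the generic type of $(X,v)$ is $\omega$-categorical.
\end{thmx}

The theorem covers all complex correspondences, including those which do not preserve $M$. It is important that $M$ consists of real points. Indeed, let $j_\Gamma$ uniformize a compact Shimura curve. The functions $j_\Gamma(g\cdot ie^t)$, for $g\in\mathrm{PSL}_2(\R)$, solve an autonomous Schwarzian equation of order three. They fill a compact $3$-manifold of complex points on which the flow is mixing and Anosov, and yet there are infinitely many Hecke correspondences.

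We do not obtain a bound for the degree of $q$, and we do not treat flows of higher dimension. \\

\textbf{Movable singularities.} After a finite quotient, the domain of complex time on which a solution is meromorphic becomes invariant under all correspondences. These domains define an invariant plurisubharmonic (psh) function $u$ of logarithmic growth. The main dynamical step is to prove that $(dd^cu)^3\neq0$. This yields an invariant Bergman metric on a covering space, so that the correspondences lie in a Lie group in which the covering group is a lattice. Hyperbolicity forces the Lie algebra to be $0$ or $\mathfrak{sl}_2(\R)$, and the real structure excludes $\mathfrak{sl}_2(\R)$.

Several ideas are borrowed. The function $u$ is analogous to the leafwise Poincar\'e metric studied by Brunella \cite{Bru}. The alternative between finiteness and a Lie group of symmetries is modelled on Margulis's commensurator theorem, and on the use of invariant metrics on coverings by Kazhdan \cite{Kaz} and Nadel \cite{Nad}. Lemma \ref{dietz} is a variant of Dietzmann's lemma. Lemma \ref{cross} is a non-linear form of Bernstein's theorem on separate analyticity, proved with Bishop's method of analytic discs. \\

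\textbf{Trajectories and geodesics.} In \cite[Corollary A]{J3}, the independence of several geodesics is deduced from their pairwise independence. Theorem \ref{A} gives unconditional statements.

\begin{corx}\label{corA}
Keep the hypotheses of Theorem \ref{A}, and let $d$ be the degree of $q$.
\begin{itemize}
\item[(i)] Among any $r$ distinct non-periodic integral curves $\R\to M$, there are $s\geq r/d$ curves $\gamma_1,\dots,\gamma_s$ such that $t\mapsto(\gamma_1(t),\dots,\gamma_s(t))$ is Zariski-dense in $X^s$.
\item[(ii)] If $\gamma:\R\to M$ is a non-periodic integral curve and $t_1,\dots,t_r$ are distinct real numbers, then $t\mapsto(\gamma(t+t_1),\dots,\gamma(t+t_r))$ is Zariski-dense in $X^r$.
\end{itemize}
This applies to the non-closed unit speed geodesics of every compact connected regular real algebraic surface of negative curvature in $\R^N$.
\end{corx}

\textbf{Organization of the article.} The first section constructs a model over which all correspondences are unramified. The second introduces the invariant psh functions. The third studies them near $M$. The fourth constructs the Lie group and proves Theorem \ref{A} and Corollary \ref{corA}.

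\tableofcontents

\section{Ramification of invariant correspondences}

Throughout the article, $(X,v)$ and $M$ are as in Theorem \ref{A}. We replace $X$ by its regular locus and identify varieties with their sets of complex points. We write $\phi_t$ for the local flow in complex time, and $TM=E^s\oplus\R v\oplus E^u$ for the Anosov splitting. For standard facts on Anosov flows, such as the density of periodic points, we refer to \cite{FH}.

\subsection{Minimality}
We start from the following results of Jaoui \cite[Sections 4.2 and 4.3]{J3}. The generic type of $(X,v)$ is orthogonal to the constants, every rational factor of positive dimension is generically finite, and pairwise independent generic solutions are independent.

\begin{lem}\label{minimal}
The generic type of $(X,v)$ is minimal. Thus two generic solutions are either independent or interalgebraic over $\C$.
\end{lem}

\begin{proof}
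By \cite[Proposition 2.3]{MoP}, a stationary type of finite rank without proper fibrations is either almost internal to a minimal type which is not locally modular, or interalgebraic with a tuple of independent realizations of a minimal type over the algebraic closure of the base. Orthogonality to the constants excludes the first case. In the second case, the order of the minimal type is $3$ or $1$, and we must exclude $1$.

Order one gives independent algebraic functions $y_1,y_2,y_3$ on $X$, with each $v(y_i)$ non-zero and algebraic over $\C(y_i)$. The finitely valued forms $dy_i/v(y_i)$ are invariant under the flow. Choose a periodic point at which their branches are regular and independent. The return map permutes these branches, so a power of its derivative fixes three independent covectors. This contradicts hyperbolicity.
\end{proof}

\subsection{Puiseux branches}
Let $K=\C(X)$, and let $\delta$ be the derivation defined by $v$ on an algebraic closure $\overline K$. Let $G$ be the group of $\C$-automorphisms of $\overline K$ which commute with $\delta$, and let $H=\operatorname{Gal}(\overline K/K)\subset G$. Each double coset $HgH$ is a finite union of cosets $g'H$. It is determined by the kernel of the map $K\otimes_\C K\to\overline K$, $a\otimes b\mapsto a\,g(b)$, which defines an invariant finite correspondence.

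We use the following consequence of the resolution theorem of McQuillan and Panazzolo.

\begin{Thm}[{\cite{MP}}]\label{MP}
A foliation by curves on a projective threefold has a normal projective birational model with canonical singularities. Every exceptional divisor over this model is invariant.
\end{Thm}

The second assertion is \cite[Corollary III.i.4]{MP}; see also \cite[Section 2]{CS}. Hence all but finitely many non-invariant divisorial valuations of $K$ are given by divisors of $X$.

For an algebraically closed field $k\supset\C$, let $\mathcal P_k=\bigcup_nk((t^{1/n}))$, with the derivation $d/dt$. Let $\sigma$ be its automorphism $t^{1/n}\mapsto e^{2\pi i/n}t^{1/n}$, whose fixed field is $k((t))$.

\begin{defn}
A \textit{Puiseux branch} is a differential $\C$-embedding $\iota:\overline K\to\mathcal P_k$ which induces a divisorial valuation on $K$. We denote by $S$ the set of $s\in G$ such that $\iota s=\sigma\iota$ for some Puiseux branch $\iota$.
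\end{defn}

\begin{lem}\label{S}
The set $S$ is invariant under conjugation in $G$ and meets finitely many cosets $gH$. There is an integer $N\geq1$ such that $s^N\in H$ for all $s\in S$.
\end{lem}

\begin{proof}
If $\iota$ is a Puiseux branch, so is $\iota g$ for every $g\in G$. This gives the first assertion.

Let $\nu$ be the valuation induced by $\iota$ on $K$, let $y$ be a uniformizer, and let $\theta>0$ be the order of $\iota y$. Then $\delta y$ has order $\theta-1$. As this lies in $\theta\mathbb Z$, we have $\theta=1/e$ for an integer $e\geq1$. If $f$ is in the valuation ring, then $\delta f/\delta y$ has order $>-\theta$, hence $\geq0$. So $\partial=\delta/\delta y$ preserves the valuation ring and $\partial y=1$. In particular, $\nu$ is not invariant. If $\nu$ is a divisor of $X$, then $\delta y$ is regular along it and $e=1$. By Theorem \ref{MP}, only finitely many $\nu$ have $e>1$.

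The completion of $K$ is $k_0((y))$, where $k_0$ is the kernel of $\partial$. The primitive $\tau=\int dy/\delta y$ without constant term has valuation $e$, so $\tau=cy_1^e$ for some $c\in k_0$ and some uniformizer $y_1$. The continuous extension of $\iota$ sends $k_0$ into $k$ and $\tau$ to $t$. Thus $\sigma$ induces on the completion the automorphism which fixes $k_0$ and multiplies $y_1$ by $e^{2\pi i/e}$. This automorphism depends only on $\nu$. If $\iota s=\sigma\iota$, it follows that $HsH$ depends only on $\nu$, and that $s^e\in H$.
\end{proof}

\begin{lem}\label{dietz}
The group $H$ has finite index in the group $H_0$ generated by $H$ and $S$.
\end{lem}

\begin{proof}
Let $s_1,\dots,s_r\in S$ represent the cosets which meet $S$. Consider the set of cosets $wH$, where $w$ is a word in $S$. It is stable under left multiplication by $H$ and by $S$. Take a shortest word representing a given coset. Using conjugation invariance from left to right, we can assume that all its letters are among the $s_i$. If one letter occurred $N$ times, the relation $ss'=(ss's^{-1})s$ would move these occurrences to the right end, where $H$ absorbs them. So the word has length at most $r(N-1)$. The set of cosets is therefore finite, and hence stable under $H_0$.
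\end{proof}

\subsection{An unramified model}
Let $K_0\subset K$ be the fixed field of $H_0$. All $H_0$-orbits in $\overline K$ are finite, so $K/K_0$ is a finite extension of differential fields. An extension of complex conjugation to $\overline K$ normalizes $H$ and sends $S$ to $S^{-1}$. So $K_0$ is stable under complex conjugation.

\begin{Prop}\label{unram}
Let $k\supset\C$ be algebraically closed, and let $K_0\to k((t))$ be a differential $\C$-embedding which induces a divisorial valuation. Every extension $\iota:\overline K\to\mathcal P_k$ sends $gK_0$ into $k((t))$, for all $g\in G$.
\end{Prop}

\begin{proof}
The embedding $\iota$ is a Puiseux branch. Since $\sigma$ fixes $\iota K_0$, it preserves $\iota\overline K$, and $s=\iota^{-1}\sigma\iota$ lies in $S$. Then $g^{-1}sg\in S$ fixes $K_0$, so $\sigma$ fixes $\iota gK_0$.
\end{proof}

The field $K_0$ has no constants outside $\C$. By the theorem of Jouanolou and Hrushovski \cite{FM}, each of its models has only finitely many invariant hypersurfaces. We can therefore fix a smooth affine real model $U$ of $K_0$ on which the vector field, still written $v$, is regular and has no invariant hypersurface. We embed $U$ as a closed subvariety of an affine space by finitely many real coordinates $f_j$, and write $q_0:X\dashrightarrow U$ for the quotient map.

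The completion of $K_0$ along a prime divisor of $U$ has the form $k_0((t))$, with $\delta=d/dt$. By Proposition \ref{unram} and purity of the branch locus, \textit{every extension $K_0\cdot gK_0$ of $K_0$ is \'etale over $U$}.

\begin{defn}
A \textit{symmetry} is a biholomorphism between connected open subsets of $U$ which preserves $v$ and whose graph lies in an algebraic threefold.
\end{defn}

The symmetries are the invertible local branches of the correspondences defined by the elements of $G$. They are stable under composition and inversion. Each of them continues meromorphically along every path in $U$.

\section{Domains of meromorphy of the flow}

In this section we attach psh functions to the flow and prove that they are invariant under symmetries. We then show that they are not trivial.

\subsection{Definition}
For $x$ in $X$ or in $U$, the functions $F_j(x',t)=f_j(\phi_tx')$ are meromorphic germs at $(x,0)$.

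\begin{defn}
Let $\Delta\subset\C$ be a simply connected domain containing $0$. The point $x$ \textit{admits} $\Delta$ if the $F_j$ extend meromorphically to a neighbourhood of $\{x\}\times\Delta$. We denote by $R(x)\in(0,\infty]$ the radius of the largest disc centred at $0$ which $x$ admits.

If $\Delta\neq\C$, let $\kappa:\mathbb D\to\Delta$ be a Riemann map with $\kappa(0)=0$. We put $u_\Delta(x)=-\log r$, where $r\leq1$ is the largest number such that $x$ admits $\kappa(r\mathbb D)$.
\end{defn}

Thus $u_\Delta\geq0$, and $u_\Delta(x)=0$ exactly when $x$ admits $\Delta$. These functions are compatible with $q_0$ wherever it is \'etale. By the theorems of Hartogs and Levi \cite{Siu}, meromorphic functions satisfy the continuity principle for analytic discs, and minus the logarithm of a radius of meromorphy is psh in the parameters. So $u_\Delta$ is psh, and $-\log R$ is psh or identically $-\infty$.

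Two further properties follow from the definition. First, $x$ admits $\Delta$ if and only if $\bar x$ admits the conjugate domain. Second, suppose that $\Delta$ is convex, $t\in\Delta$, and the flow of $x$ is defined along $[0,t]$. Then $x$ admits $\Delta$ if and only if $\phi_tx$ admits $\Delta-t$.

On $U$, the field $v$ is the restriction of a polynomial field. Its flow therefore exists for $|t|<c(2+|x|)^{-C}$, and
\begin{equation}\label{growth}
0\leq u_\Delta(x)\leq C_\Delta\log(2+|x|)\qquad(x\in U).
\end{equation}

\subsection{Invariance under symmetries}

\begin{Prop}\label{invariance}
Every symmetry $g$ satisfies $u_\Delta\circ g=u_\Delta$.
\end{Prop}

\begin{proof}
Let $V$ be a ball on which $g$ is defined, and let $\Delta'\ni0$ be simply connected. Suppose that the flow extends to a meromorphic map $\Phi$ from $V\times\Delta'$ to a projective model of $U$. It suffices to extend $g\circ\Phi=\Phi\circ(g\times\mathrm{id})$ to $V\times\Delta'$, since we can then exchange $g$ and $g^{-1}$. This germ is algebraic over the field of meromorphic functions, so it defines a connected finite branched covering $W$ of $V\times\Delta'$.

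Let $D\subset V\times\Delta'$ be an irreducible hypersurface which is generically a graph $t=\tau(x)$. We claim that $W$ is unramified along $D$. This is clear if $\Phi(D)$ is Zariski-dense. Otherwise, $\operatorname{ord}_D\circ\Phi^*$ is a non-trivial valuation of $K_0$, and it is divisorial. To see this, blow up its centre as long as the centre has codimension at least two. Each blow-up lowers the order along $D$ of the $3\times3$ minors of $d\Phi$, so the process stops. Now expansion in powers of $t-\tau(x)$ gives an embedding of $K_0$ as in Proposition \ref{unram}, and the claim follows.

By purity, $W$ is unramified over $(V\setminus D')\times\Delta'$ for some hypersurface $D'\subset V$. The map $g$ gives a section over the deformation retract $(V\setminus D')\times\{0\}$. Hence $W$ has degree one.
\end{proof}

\subsection{Existence of movable singularities}

\begin{Prop}\label{finite}
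The function $R$ is not identically infinite on $X$.
\end{Prop}

\begin{proof}
Assume that the $F_j$ are meromorphic on $X\times\C$. We count the zeros of one of them along a strong unstable leaf in two ways.

\textit{The lower bound.} At a general point of $M$, some $f_j$ is regular and $df_j(E^u)\neq0$. Subtract a constant to obtain a real function $f$ which vanishes at this point, and let $F$ be the extension of $f\circ\phi_t$. All strong unstable leaves are dense \cite{Pla}. By compactness, every strong unstable segment longer than some fixed length contains a zero of $f$ at which $f$ is regular.

Choose a periodic point $p$ at which $f$ is regular and non-zero, and a period $T$ for which the unstable multiplier is $e^{\chi T}>1$. Koenigs's theorem gives an analytic parametrization $\Pi:\R\to M$ of the strong unstable leaf of $p$ with $\phi_T\Pi(y)=\Pi(e^{\chi T}y)$. The function
$$E(y,t)=F\big(\Pi(ye^{-\chi t}),t\big)$$
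is meromorphic where $|ye^{-\chi t}|$ is small, and it is $T$-periodic in $t$. So it extends meromorphically to $\C\times\C/T\mathbb Z\simeq\C\times\C^*$. On this manifold we can write $E=E_1/E_0$, where $E_0,E_1$ are holomorphic and have a discrete set of common zeros. We have $E_1(0,0)\neq0$.

The length of $\Pi([-r,r])$ grows at least like a positive power of $r$. Hence there is $\beta>0$ such that, for large $r$ and all $a\in[0,T]$, the function $E_1(\cdot,a)$ has at least $r^\beta$ zeros in $[-r,r]$.

\textit{The upper bound.} Put
$$h(y,t)=\int_0^T\log\|(E_0,E_1)(y,t+a)\|\,da,\qquad k(t)=h(e^{\chi t},t),\qquad\ell=2\pi/\chi.$$
The function $h$ is psh and independent of $\re t$, so it is convex in $\im t$. Therefore
\begin{equation}\label{convex}
k(t+i\ell)-2k(t)+k(t-i\ell)\geq0.
\end{equation}
Up to a constant factor, the Laplacian of $k$ is the average over $a\in[0,T]$ of the spherical area densities of the functions $t\mapsto F(\Pi(e^{-\chi a}),t+a)$.

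For $x\in M$, $c\in\mathbb P^1$ and $t$ in a fixed compact rectangle, the number of isolated solutions of $F(x,t)=c$ is uniformly bounded. This follows from the uniform finiteness of fibres in compact analytic families \cite{BM}. Since $F(x,t+a)=F(\phi_ax,t)$, the same bound holds on all real translates of the rectangle. Convolve $k$ with a radial bump function of integral one. We obtain a smooth function $\tilde k\geq k$ which satisfies (\ref{convex}) and has bounded Laplacian on $|\im t|\leq\ell$.

Let $I(a)=\int_{-\ell}^\ell\tilde k(a+is)(\ell-|s|)\,ds$. Integration by parts gives
$$I''(a)=\int_{-\ell}^\ell\nabla^2\tilde k(a+is)(\ell-|s|)\,ds-\big(\tilde k(a+i\ell)-2\tilde k(a)+\tilde k(a-i\ell)\big)\leq C.$$
So $I(a)\leq C(1+a^2)$. For $0\leq s\leq\ell$, convexity gives $(\ell-s)h(y,is)+s\,h(y,i(s-\ell))\geq\ell h(y,0)$. Consequently
$$\ell\int_0^\ell h(e^{\chi(a+is)},0)\,ds\leq I(a).$$
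The mean of $h(\cdot,0)$ on the circle $|y|=r$ is thus at most $C\log^2r$ for large $r$. Apply Jensen's formula to $E_1(\cdot,a)$ and integrate over $a\in[0,T]$; note that $\log|E_1(0,a)|$ is integrable. We get $r^\beta=O(\log^2r)$, which is absurd.
\end{proof}

Since $M$ is totally real of maximal dimension, it is not pluripolar. So the number $\rho=\inf_MR$ is finite, and it is positive by compactness. We put
$$\Sigma_\epsilon=\{|\im t|<\epsilon\},\qquad u=u_{\Sigma_\rho},\qquad B=\{x\in X:u(x)=0\}.$$
Gluing the discs of radius $\rho$ along a real orbit shows that $M\subset B$. The set $B$ is invariant under the flow in real time.

\section{Mixing Anosov flows in the complex domain}

The aim of this section is to prove that $B$ contains no analytic disc through a typical point of $M$, and that $(dd^cu)^3\neq0$.

\subsection{Complex plaques}
Fix an analytic Riemannian metric on $M$. For $x\in M$ and unit vectors $e_u\in E^u_x$, $e_s\in E^s_x$, the map $(z,\zeta,t)\mapsto\phi_t\exp_x(ze_u+\zeta e_s)$ extends to a holomorphic chart of uniform size. We call it the \textit{chart at $x$}. Up to the signs of $z$ and $\zeta$, it depends continuously on $x$. For a fixed large $T$, the map $\phi_T$ is written in the charts at $x$ and $\phi_Tx$ as
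$$(Z,t)\mapsto(P_x(Z),\,t+O(|Z|)),\qquad Z=(z,\zeta),\qquad P_x(Z)=(\lambda_uz,\lambda_s\zeta)+O(|Z|^2),$$
where $|\lambda_u|\geq4$, $|\lambda_s|\leq1/4$, and the error terms depend only on $Z$.

The Hadamard--Perron theorem for these holomorphic maps gives the \textit{unstable curve} of $x$, a holomorphic graph over the $z$-axis which is tangent to it at $0$. The \textit{unstable plaque of size $r$} of $x$ is the product of the part $|z|<r$ of this curve with the disc $|t|<r$. It complexifies the local weak unstable manifold. The backward real orbit of any of its points converges to $\phi_{is}M$ for some real $s=O(r)$. Stable curves and plaques are defined in the same way.

In the chart at $x_0\in M$, the unstable plaques of the nearby points of $M$ have equations $\zeta=h(z,\xi)$, where $\xi=h(0,\xi)$ is real. We write $N^u$ for the germ at $x_0$ of their union, and $N^s$ for its stable counterpart.

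\begin{lem}\label{lip}
The Lipschitz constant of $h(z,\xi)-\xi$ on $\{|z|,|\xi|\leq r\}$ tends to $0$ with $r$.
\end{lem}

\begin{proof}
We use the usual bounded distortion argument. Let $x=(0,\xi)$, $x'=(0,\xi')$, $p=(z,h(z,\xi))$ and $p'=(z,h(z,\xi'))$. Iterate the four points backwards in the charts along the orbit of $x$. Stop at the first step $n$ where $|x_n-x_n'|$ exceeds a fixed small constant. For $k\leq n$, the distances $|p_k-x_k|$ and $|p_k'-x_k'|$ are $O(2^{-k})$.

The chords $p_k-p_k'$ and $x_k-x_k'$ lie in the stable cone. They are carried to the next chords by two linear maps which differ by $O(2^{-k})$ and contract the projectivized cone. So their directions differ by $O(\theta^k)$ for some $\theta<1$, and the ratio of their lengths changes by a factor $1+O(\theta^k)$ at each step. This ratio is bounded at step $n$, hence at step $0$.

Thus $(h(z,\xi)-h(z,\xi'))/(\xi-\xi')$ is bounded on a fixed disc. By the Schwarz lemma, it equals $1+O(|z|)$. Cauchy's estimates and $\partial_zh(0,0)=0$ give $\partial_zh=O(r)$.
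\end{proof}

\begin{lem}\label{cross}
Let $w$ be psh near $x_0\in M$. If $w\leq c$ on $N^u\cup N^s$, then $w\leq c$ near $x_0$.
\end{lem}

\begin{proof}
Fix a small $\epsilon>0$. By Lemma \ref{lip}, there is an $\epsilon$-Lipschitz map $\Lambda:\C^2\to\R^2$, with $\Lambda(0)=0$, such that near the origin $N^s$ and $N^u$ are the zero sets of the two coordinates of $\im Z-\Lambda(Z)$. Choose two smooth real functions on the circle with mean one and disjoint supports, and let $\beta$ be the diagonal matrix with these entries.

Let $Z_0\in\C^2$ be small. For $Z\in L^2(S^1,\C^2)$, let $\mathcal TZ$ be the boundary value of the holomorphic disc with centre $Z_0$ and imaginary part
$$\Lambda(Z)+\beta\cdot\big(\im Z_0-\operatorname{mean}\Lambda(Z)\big).$$
Harmonic conjugation is bounded on $L^2$ and on $W^{1,2}$. So, for small $\epsilon$, the map $\mathcal T$ is a contraction of $L^2$ and preserves a ball of $W^{1,2}$ of radius $C|Z_0|$. This ball is closed in $L^2$. The fixed point is a disc of size $O(|Z_0|)$, continuous up to the boundary, with centre $Z_0$. At each boundary point, one coordinate of $\im Z-\Lambda(Z)$ vanishes. Apply the maximum principle to this disc, keeping $t$ constant.
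\end{proof}

\subsection{Two consequences of mixing}
Let $\mu$ be the Bowen--Margulis measure. It is mixing and has full support. In the local coordinates given by the two weak foliations and time, it is equivalent to a product $m^u\times m^s\times dt$ of Margulis measures. The flow multiplies these measures by constants. By bounded distortion, they are doubling measures on intervals.

\begin{lem}\label{thin}
Let $w\not\equiv-\infty$ be psh on a connected neighbourhood of $M$.
\begin{itemize}
\item[(a)] We have $w>-\infty$ at $\mu$-almost every point.
\item[(b)] If $w\leq c$ at $\mu$-almost every point, then $w\leq c$ on $M$.
\item[(c)] If $w\leq c$ on the unstable plaque of size $r$ of $\mu$-almost every point, then $w\leq c$ on the germ $N^u$ at every point of $M$.
\end{itemize}
\end{lem}

\begin{proof}
A doubling measure $m$ on an interval satisfies $m(J)\leq C(|J|/|I|)^\theta m(I)$ for all subintervals $J\subset I$, with some $\theta>0$. So a set of positive measure is not polar, and a set of full measure in $I$ has logarithmic capacity at least $c|I|$. By Wiener's criterion \cite[Section 5.4]{Ran}, a set of full measure is non-thin at every point of the interval. The same holds for bi-Lipschitz images of the interval in $\C$.

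Statement (c) follows by restricting $w$ to the lines on which $z$ and $t$ are constant, and using Lemma \ref{lip}. For (a) and (b), use Fubini's theorem and apply these remarks three times: along the orbits, then inside the unstable plaques, then across the plaques.
\end{proof}

By (b) and ergodicity, $\mu$-almost every $x$ satisfies $\liminf_{a\to+\infty}R(\phi_ax)=\rho$. For such a point,
\begin{equation}\label{time}
u(\phi_tx)>0\quad\text{for all small non-real }t.
\end{equation}
Indeed, otherwise $x$ would admit a vertical translate of $\Sigma_\rho$ and its conjugate, hence a strip wider than $\Sigma_\rho$.

\begin{lem}[after Plante \cite{Pla}]\label{closed}
There is no continuous closed $1$-form $\alpha$ on $M$ with $\alpha(v)=1$.
\end{lem}

\begin{proof}
Approximating $\alpha$ by a smooth closed form with rational periods gives a connected global cross-section. Its return map is an Anosov diffeomorphism of a closed surface. By Franks's theorem \cite{Fra}, the surface is a torus and the action on its first homology is hyperbolic. So $M$ has first Betti number one, and the periods of $\alpha$ form a discrete group. Integrating $\alpha$ maps the flow onto a rotation of a circle, which contradicts mixing.
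\end{proof}

\subsection{Singularities along the plaques}

\begin{Prop}\label{holes}
Let $\epsilon,r>0$ be small. The set of $x\in M$ whose unstable plaque of size $r$ contains a point not admitting $\Sigma_\epsilon$ is not $\mu$-null. The same holds for stable plaques.
\end{Prop}

\begin{proof}
Reversing time if necessary, suppose that the first set is null. By Lemma \ref{thin}(c), the points of $N^u$ admit $\Sigma_\epsilon$. They therefore admit the half-strip $\Delta=\Sigma_\epsilon\cap\{\re t>-\epsilon\}$. The points of $N^s$ also admit $\Delta$, because $\epsilon$ is small and their forward orbits stay close to $M$. Apply Lemma \ref{cross} to $u_\Delta$. We find that the $F_j$ are meromorphic on $V\times\Delta$, for a connected neighbourhood $V$ of $M$ which we take stable under conjugation.

For $x\in V$, let $\rho^+(x)\geq\epsilon$ be the supremum of the $b$ such that the $F_j$ extend meromorphically to
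$$V'\times\{\re t>a,\ -\epsilon<\im t<b\}$$
for some $a$ and some neighbourhood $V'$ of $x$. Put $\rho^-(x)=\rho^+(\bar x)$. These functions are lower semicontinuous, and
\begin{equation}\label{shift}
\rho^\pm(\phi_tx)=\rho^\pm(x)\mp\im t\quad\text{for small }t.
\end{equation}
At $\mu$-almost every point we have $\rho^+=\rho^-\leq\liminf_{a\to+\infty}R(\phi_ax)<\infty$.

We claim that $-\rho^+$ is psh. Let $x(\lambda)$, $|\lambda|\leq1$, be a small affine disc in a chart. Let $Q$ be a polynomial with $\re Q(0)=0$ and $0<\im Q(\lambda)<\rho^+(x(\lambda))$ for $|\lambda|=1$. It suffices to show that $\rho^+(x(0))\geq\im Q(0)$. Consider the discs
$$\lambda\mapsto\big(x(\lambda)+y,\ a+\theta Q(\lambda)\big),\qquad0\leq\theta\leq1.$$
By compactness of the circle, their boundaries lie in the domain of meromorphy for all small $y$ and all large real $a$. For $\theta=0$, the whole discs lie in $V\times\Delta$. The continuity principle extends the $F_j$ along these discs. Their centres fill the required product, which proves the claim.

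The function $w=-\rho^+-\rho^-$ is thus psh, and it is invariant under the local complex flow by (\ref{shift}). Let $c$ be its maximum on $M$. Following real orbits and using upper semicontinuity, we get $w\leq c$ on $N^s\cup N^u$ at every point of $M$. By Lemma \ref{cross}, $w\leq c$ near $M$. So $w$ has an interior maximum and is constant near $M$.

It follows that $\rho^+$ is pluriharmonic near $M$. The restriction of $d^c\rho^+$ to $M$ is a closed form, and by (\ref{shift}) it takes a non-zero constant value on $v$. This contradicts Lemma \ref{closed}.
\end{proof}

\subsection{Peak points}
The function $u$ need not be continuous. However, on a small strictly pseudoconvex neighbourhood of $M$ there is a psh function $\psi<0$, not identically $-\infty$, such that $u$ is continuous on each closed set $\{\psi\geq-j\}$. This follows from the quasi-continuity theorem \cite{BT}: take decreasing open sets of rapidly decreasing capacity outside which $u$ is continuous, and sum their relative extremal functions. In particular:
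\begin{itemize}
\item[$(*)$] If $u>0$ on a compact set and $j\geq1$, then $\psi<-j$ at all points of $B$ close enough to that set.
\end{itemize}

\begin{Prop}\label{peak}
For $\mu$-almost every $x$, there are arbitrarily small open neighbourhoods $O$ of $x$ and psh functions $\varphi$ near $\overline O$ such that
$$\varphi(x)\geq-3,\qquad\varphi\leq-4\ \text{ on }B\cap\partial O,\qquad\varphi\leq c\psi+C\ \text{ on }\overline O,$$
for some constants $c,C>0$.
\end{Prop}

\begin{proof}
Fix $r>0$, small compared with $\rho$ and with the size of the charts. It is enough to construct $O$ of size $r$ for almost every $x$. Call a point of $M$ \textit{good} if it lies in the support of the restriction of $\mu$ to $\{\psi\geq-j\}$ for some $j$. By Lemma \ref{thin}(a), almost every point is good.

\textit{Step 1: two holes in $B$.} By Proposition \ref{holes}, there is a point of $M$ all of whose $\phi_T$-iterates are good, and whose unstable curve contains a point with $|z|<r$ at which $u_{\Sigma_{\rho/2}}>0$. This second point is not the origin. A subharmonic function which is positive at a point is positive on arbitrarily small circles around that point \cite[Section 5.4]{Ran}. Choose such a circle, not enclosing the origin, and iterate it backwards. The imaginary shifts in the coordinate $t$ add up to $O(r)$. By Koebe's distortion theorem, we obtain a constant $L\geq0$ and the following data:
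\begin{itemize}
\item a good point $x_1$, a Jordan domain $J_1\subset\{|z|<r\}$ with $0\notin\overline{J_1}$, and a point $z^*\in J_1$ with $\operatorname{dist}(z^*,\partial J_1)\geq e^{-L}|z^*|$;
\item a compact set $C_1$ on which $u>0$, namely the product of $\{|t|\leq\rho/4\}$ with the part of the unstable curve of $x_1$ lying over $\partial J_1$.
\end{itemize}
Here $|z^*|$ can be made arbitrarily small while $L$ stays fixed. Stable curves give in the same way $x_2,J_2,\zeta^*,C_2$, and we may use the same $L$. Put $L'=2L+5$, and arrange that $|z^*|/(r-|z^*|)$ and $|\zeta^*|/(r-|\zeta^*|)$ are at most $e^{-L'}$.

\textit{Step 2: a dynamical box.} Take $x$ satisfying (\ref{time}) and $\psi(x)>-\infty$, and typical for the ergodic map $\phi_T$. Write $x^k=\phi_{kT}x$. There are an integer $j\geq1$ with $\psi(x)\geq-j$, and arbitrarily large $m,n$ such that $x^m$ is arbitrarily close to $x_1$, $x^{-n}$ is arbitrarily close to $x_2$, and $\psi\geq-j$ at $x^m$ and $x^{-n}$.

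For $p$ near $x$, let $(z_k,\zeta_k,t_k)$ be the coordinates of $\phi_{kT}p$ in the chart at $x^k$. We choose the signs at $x^m$ and $x^{-n}$ to match those at $x_1$ and $x_2$. Put $\eta=r/\sqrt{L'}$, and define $O$ by
$$|z_k|,|\zeta_k|<r\ \ (-n\leq k\leq m),\qquad|\re t_0|<r,\qquad|\im t_0|<\eta,\qquad z_m\notin\overline{J_1},\qquad\zeta_{-n}\notin\overline{J_2}.$$
On $\overline O$, the cone estimates for the maps $P_{x^k}$ give
$$|z_k|,|\zeta_k|\leq r\max(2^{k-m},2^{-k-n}),\qquad|\zeta_m|,|z_{-n}|\leq r/2,\qquad t_k=O(r).$$
Moreover, $(z_m,\zeta_m)$ is within $O(2^{-m})$ of the unstable curve of $x^m$, and $(z_{-n},\zeta_{-n})$ is within $O(2^{-n})$ of the stable curve of $x^{-n}$. Every point of $\partial O$ therefore satisfies one of the conditions
$$\text{(I)}\ \ |z_m|=r,\ \ |\zeta_{-n}|=r,\ \text{ or }|\re t_0|=r;\qquad\text{(II)}\ \ z_m\in\partial J_1,\ \ \zeta_{-n}\in\partial J_2,\ \text{ or }|\im t_0|=\eta.$$

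\textit{Step 3: the peak function.} Put
$$\varphi=\log\frac{|z^*|}{|z_m-z^*|}+\log\frac{|\zeta^*|}{|\zeta_{-n}-\zeta^*|}-\frac{L'}{r^2}\re(t_0^2)+\frac1j\big(\psi+\psi\circ\phi_{mT}+\psi\circ\phi_{-nT}\big).$$
This function is psh near $\overline O$, and $\varphi(x)\geq-3$. On $\overline O$, its four terms are at most $L$, $L$, $1$ and $0$ respectively. In case (I), one of the first three bounds improves by at least $L'$.

In case (II), either $\phi_{mT}p$ is close to $C_1$, or $\phi_{-nT}p$ is close to $C_2$, or $p$ is close to the compact set $\{\phi_tx:|\re t|\leq r,\ |\im t|=\eta\}$. The function $u$ is positive on these three sets. If $p\in B$, its images under the real flow are in $B$ as well. By $(*)$, for a suitable choice of $m$ and $n$, the last term of $\varphi$ is then less than $-L'$.

In all cases, $\varphi\leq2L+1-L'=-4$ on $B\cap\partial O$.
\end{proof}

\begin{cor}\label{MA}
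For $\mu$-almost every $x$, no non-constant holomorphic disc through $x$ is contained in $B$, and $x$ lies in the support of $(dd^cu)^3$.
\end{cor}

\begin{proof}
The first assertion follows from the maximum principle for $\varphi$. For the second, suppose that $(dd^cu)^3=0$ near $\overline O$. The compact set $\overline O\cap\{\varphi\geq-7/2\}$ lies in some $\{\psi\geq-j\}$. So $u$ is continuous on it, and positive on its intersection with $\partial O$. For a large constant $A$, we thus have $Au\geq\varphi+7/2$ in $O$ near $\partial O$. By the comparison principle \cite{BT}, this inequality holds throughout $O$. At $x$ it gives $0\geq1/2$.
\end{proof}

\section{Finiteness of the invariant correspondences}

We now regard $u$ as a function on $U$. It is invariant under symmetries and under conjugation, and it satisfies (\ref{growth}). By Corollary \ref{MA}, the measure $(dd^cu)^3$ on $U$ is not zero.

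\subsection{An invariant Bergman metric}

\begin{lem}\label{big}
The measure $(dd^cu)^3$ is finite. There are $\epsilon>0$ and a psh function $w\not\equiv-\infty$ on $U$ such that $w+\epsilon\log(1+|x|^2)\leq u$.
\end{lem}

\begin{proof}
Choose a smooth projective compactification of $U$ whose boundary is the support of an effective ample divisor. It carries a K\"ahler form $\theta$ with a potential $\vartheta$ on $U$ comparable to $\log(2+|x|)$. After scaling $\theta$, the function $u-\vartheta$ extends to a $\theta$-psh function. Its non-pluripolar Monge--Amp\`ere mass is $\int_U(dd^cu)^3$, which is therefore finite \cite{GZ}.

By a lemma of Darvas, Di Nezza and Lu \cite[Lemma 4.3]{DDL}, a $\theta$-psh function $\varphi$ of positive non-pluripolar mass satisfies $b\varphi\geq\varphi'$ for some $b>1$ and some $\theta$-psh function $\varphi'$. So $u\geq(\varphi'+\vartheta)/b+(1-1/b)\vartheta$.
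\end{proof}

Let $\widetilde U\to U$ be the smallest connected covering on which all symmetries continue to single-valued meromorphic maps. It exists by Section 1.3 and is Galois. Let $\Gamma$ be its group.

Every local lift of a symmetry $g$ extends to a biholomorphism between the complements of two proper analytic subsets of $\widetilde U$. Indeed, outside such a subset, $g$ continues to a local biholomorphism from $\widetilde U$ to $U$. The image of a loop has trivial monodromy on every symmetry $g'$, since $g'\circ g$ is again a symmetry. So this map lifts to $\widetilde U$, and the same argument applies to $g^{-1}$. These lifts form a group $\widetilde G\supset\Gamma$. \textit{Our goal is to prove that $[\widetilde G:\Gamma]$ is finite.}

Fix an integer $m\geq9/\epsilon$. Let $\mathcal H$ be the Hilbert space of holomorphic $3$-forms $\eta$ on $\widetilde U$ with $\int|\eta|^2e^{-mu}<\infty$. Since $u$ is locally bounded, such forms extend across analytic subsets. Hence $\widetilde G$ acts unitarily on $\mathcal H$.

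The points near which $e^{-mw}$ is not integrable form a proper algebraic subset of $U$, by the coherence of multiplier ideals on the compactification \cite{Dem}. Let $U'$ be a real affine open subset which avoids this set and carries a nowhere vanishing algebraic $3$-form $\eta_0$. Let $\widetilde U'$ be its preimage. For $x_1,x_2\in U'$, the weight
$$mw+4\log|x-x_1|^2+4\log|x-x_2|^2+\log(1+|x|^2)$$
is strictly psh and at most $mu+C$. The $L^2$ estimates for $\bar\partial$ on the Stein manifold $\widetilde U$ \cite{Dem} give elements of $\mathcal H$ with prescribed $1$-jets at any two points above $x_1,x_2$. Evaluation therefore defines an injective immersion $\widetilde U'\to\mathbb P(\mathcal H^*)$, which is equivariant under $\widetilde G$.

Let $Y$ be the union of the $\widetilde G$-translates of $\widetilde U'$, taken in the Hausdorff space of germs of $3$-dimensional complex submanifolds of $\mathbb P(\mathcal H^*)$. It is a connected K\"ahler manifold with a real-analytic metric. The complement of $\widetilde U'$ in $Y$ is locally contained in a proper analytic subset. The group $\widetilde G$ acts faithfully on $Y$ by holomorphic isometries. The field $v$, the function $u$ and the forms of $\mathcal H$ extend to $Y$ by equivariance.

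Let $\G$ be the closure of $\widetilde G$ in the isometry group of $Y$. By the Myers--Steenrod theorem, it is a Lie group which acts properly. It preserves the complex structure, $v$ and $u$. The lifts of complex conjugation act on $Y$ and normalize $\G$.

\begin{lem}\label{lattice}
The group $\Gamma$ is a lattice in $\G$. In particular, $\G$ is unimodular.
\end{lem}

\begin{proof}
The subgroup $\Gamma$ is discrete, since it is a covering group. The $\G$-invariant measure $\lambda=(dd^cu)^3$ does not charge analytic subsets, so it has finite mass on $\Gamma\backslash Y$. Take a continuous function $f\geq0$ with compact support and $\int f\,d\lambda>0$. For a left Haar measure on $\G$, unfolding gives
$$\operatorname{vol}(\Gamma\backslash\G)\int_Yf\,d\lambda=\int_{\Gamma\backslash Y}\int_\G f(g^{-1}y)\,dg\,d\lambda(y).$$
The inner integral on the right is bounded, by properness.
\end{proof}

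It remains to show that the Lie algebra $\g$ of $\G$ is zero.

\subsection{Infinitesimal symmetries}
Let $X'\subset X$ be a real Zariski-open subset on which $q_0$ is an \'etale map to $U'$, and put $M'=M\cap X'$. Pulling back $\g$ gives a local system $(\g_x)_{x\in X'}$ of real Lie algebras of holomorphic vector fields. These fields commute with $v$, and their real flows preserve $B$ and the metric. The monodromy acts through $\operatorname{Ad}(\Gamma)$, so it has determinant $\pm1$.

If $x$ and $\phi_ax$ lie in $M'$, then $(\phi_a)_*$ maps $\g_x$ to $\g_{\phi_ax}$ by parallel transport. To see this, deform $[0,a]$ slightly in complex time so that the orbit stays in $X'$.

\begin{Prop}\label{lie}
Suppose that $\g\neq0$. Then $\g\simeq\mathfrak{sl}_2(\R)$. At each periodic point $x\in M'$, the fields of $\g_x$ are real and evaluation maps $\g_x$ isomorphically onto $T_xM$.
\end{Prop}

\begin{proof}
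For $x\in M'$, conjugation preserves $\g_x$. Suppose that $\g_x$ contains $i\xi$, with $\xi$ real and non-zero. The real flow of $\xi$ preserves $M\subset B$, and the real flow of $i\xi$ preserves $B$. So the local complex orbits of $\xi$ through the nearby points of $M$ lie in $B$. This contradicts Corollary \ref{MA}. Hence all elements of $\g_x$ are real.

Now let $x\in M'$ be periodic, and let $A$ be the derivative of the return map. We double the period if necessary, so that the eigenvalues of $A$ are $\lambda_s<1<\lambda_u$, all positive. A Killing field which vanishes at $x$ is determined by its linear part. For a field of $\g_x$, this linear part is an infinitesimal rotation about $v$. The line of such rotations is not normalized by $A$. So evaluation embeds $\g_x$ in $T_xM$, as an $A$-invariant subspace on which $A$ has determinant one. This subspace is $\R v$, $E^s\oplus E^u$ or $T_xM$.

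We make two observations.

(1) \textit{The field $v$ is not in $\g_x$.} Otherwise, by analyticity, $v$ would be a Killing field on all of $X'$. Almost all real orbit segments near $x$ stay in $X'$. So the return map would be an isometry near $x$, which is false.

(2) \textit{No local system of subalgebras of $\g$ evaluates onto $E^s\oplus E^u$ at all periodic points of $M'$.} Otherwise, by density, it would span $E^s\oplus E^u$ outside a proper analytic subset of $M'$. Let $\alpha$ be the continuous form on $M$ with kernel $E^s\oplus E^u$ and $\alpha(v)=1$. It would be analytic and closed outside that subset. Proper analytic subsets are removable for continuous closed forms \cite{HP}. So $\alpha$ would be closed on $M'$, and then on $M$, contrary to Lemma \ref{closed}.

Observation (2) excludes $\dim\g=2$. If $\dim\g=1$, a generator has the form $fv$ on $M'$ and is well defined up to sign. Then $f^2$ is continuous and constant on the part of each orbit lying in $M'$. There is a dense orbit, so $f^2$ is constant, contrary to (1).

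Thus $\dim\g=3$. Let $e_0,e_+,e_-$ be eigenvectors in $\g_x$ for the eigenvalues $1,\lambda_u,\lambda_s$, with $e_0(x)=v(x)$. The return map is an automorphism of $\g_x$, and $\g$ is unimodular. So $[e_0,e_\pm]=\pm\chi e_\pm$ and $[e_+,e_-]=\kappa e_0$ for some real $\chi,\kappa$. If $\chi=0$, then $e_0$ and $v$ both commute with the locally transitive algebra $\g_x$. They agree at $x$, so they are equal, contrary to (1). Hence $\chi\neq0$ at every periodic point. If $\g$ were solvable, $\kappa$ would vanish at every periodic point, and $[\g,\g]$ would contradict (2). So $\g\simeq\mathfrak{sl}_2(\R)$.
\end{proof}

\subsection{The case of $\mathfrak{sl}_2(\R)$}

\begin{Prop}\label{discrete}
The group $\G$ is discrete.
\end{Prop}

\begin{proof}
Suppose not, so that Proposition \ref{lie} applies. Let $y\in\widetilde U'$ lie above the image of a periodic point of $M'$. Let $\mathcal C$ be the Casimir element of $\g$, acting as a holomorphic differential operator on $Y$. It commutes with $\G$. Let $\Xi$ be the wedge product of a basis of $\g$. This holomorphic trivector field is $\G$-invariant up to sign, and $\Xi(y)\neq0$.

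Let $\mathcal E$ be the space of holomorphic sections $\omega$ of $K_Y^{\otimes2}$ with $\|\omega\|=\int|\omega|e^{-mu}<\infty$. The group $\G$ acts on it by isometries. Write $F_\omega$ for the holomorphic function $\omega(\Xi,\Xi)$. The mean value inequality near $y$, applied to $g^*\omega$, and properness give
$$\int_\G|F_\omega(gy)|\,dg\leq C\|\omega\|.$$

\textit{Step 1: a Bernstein inequality.} We show that, for all $\omega\in\mathcal E$,
\begin{equation}\label{bernstein}
\int_\G|\mathcal CF_\omega(gy)|\,dg\leq C\int_\G|F_\omega(gy)|\,dg.
\end{equation}
For $\omega\neq0$, let $\Psi_\omega(x)$ be the logarithm of the sum of $|\omega/\eta_0^2|$ over the fibre of $x\in U'$. This function is psh. Let $|x|$ now denote the norm in a closed affine embedding of $U'$. Each $x$ is the centre of a coordinate ball of radius at least $(2+|x|)^{-C}$, on which $e^{mu}$ and the density of $|\eta_0|^{\pm2}$ are at most $(2+|x|)^C$. The mean value inequality gives
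$$\Psi_\omega\leq C_0\log(2+|x|)+C_\omega,$$
where $C_0$ does not depend on $\omega$.

The psh functions $\Psi$ on $U'$ with $\sup(\Psi-C_0\log(2+|x|))=0$ form a relatively compact family in $L^1_{loc}$, as one sees on a projective compactification \cite{GZ}. They are therefore uniformly integrable on a small ball $b$ of real points. By Jensen's inequality, for each compact set $V\subset U'$,
$$\sup_Ve^{\Psi_\omega}\leq C\int_be^{\Psi_\omega}.$$
Take for $V$ a small neighbourhood of the image of $y$. Take $b$ inside the image of $\Omega y$, where $\Omega$ is a small neighbourhood of the identity in $\G$. Cauchy's estimates give
$$\sum_{\gamma\in\Gamma}|\mathcal CF_\omega(\gamma y)|\leq C\int_\Omega\sum_{\gamma\in\Gamma}|F_\omega(\gamma hy)|\,dh.$$
Apply this to $g^*\omega$ and integrate over $g\in\G/\Gamma$. Since $\G$ is unimodular, we obtain (\ref{bernstein}).

\textit{Step 2: a positive function.} The lift of conjugation which fixes $y$ commutes with the identity component $\G^0$, because the fields of $\g$ are real. It therefore fixes $\G^0y$ pointwise. Choose $\eta\in\mathcal H$ which is real for this involution and does not vanish at $y$. Then $\eta^2\in\mathcal E$, and $F_{\eta^2}\geq0$ on $\G^0y$.

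Let $\omega=\int\beta(g)\,g^*\eta^2\,dg$, where $\beta$ is a non-negative smooth bump function near the identity of $\G^0$. Each $\mathcal C^kF_\omega$ again comes from an element of $\mathcal E$, obtained by replacing $\beta$ by $\mathcal C^k\beta$. So we can iterate (\ref{bernstein}). The function $\Phi(g)=F_\omega(gy)$ on $\G^0$ is non-negative, is not zero, and satisfies
$$\|\mathcal C^k\Phi\|_{L^1(\G^0)}\leq C^{k+1}\qquad(k\geq0).$$

\textit{Step 3: its spherical transform.} Pull back the spherical functions $\varphi_s$ of $\mathrm{PSL}_2(\R)$ to its covering group $\G^0$. They are holomorphic in $s$ and bounded by $1$ for $|\im s|\leq1/2$, and $\varphi_0>0$. With the usual normalization, $\mathcal C\varphi_s=-(s^2+\frac14)\varphi_s$. The function $\widehat\Phi(s)=\int\Phi\varphi_s$ is thus holomorphic for $|\im s|<1/2$.

We can integrate by parts, since the derivatives fall on $\beta$. This gives $(s^2+\frac14)^k|\widehat\Phi(s)|\leq C^{k+1}$ for all real $s$ and all $k$. So $\widehat\Phi$ vanishes for large real $s$, hence identically. But $\widehat\Phi(0)>0$, a contradiction.
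\end{proof}

\subsection{Proof of Theorem \ref{A}}
By Lemma \ref{lattice} and Proposition \ref{discrete}, $\Gamma$ has finite index in $\widetilde G$. Every correspondence of $U$ defined by an element of $G$ has a local branch which is a symmetry, and it is determined by the double coset in $\Gamma\backslash\widetilde G/\Gamma$ of a lift of this branch. So there are finitely many such correspondences. Consequently, every element of $K_0$ has a finite $G$-orbit.

Let $K_1\subset K$ be the fixed field of $G$. It is a differential field, stable under conjugation, and $K/K_1$ is finite. It therefore defines a generically finite real rational factor $q:(X,v)\dashrightarrow(X_1,v_1)$.

Let $a,b$ be generic solutions which are not independent. By Lemma \ref{minimal}, they are interalgebraic. The corresponding embeddings of $K$ then extend to differential embeddings of $\overline K$ with the same image. These differ by an element of $G$, so they agree on $K_1$, which means that $q(a)=q(b)$.

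Generic solutions with distinct images under $q$ are thus pairwise independent. They are independent by Jaoui's theorem. Solutions with the same image are interalgebraic, and the formula of Theorem \ref{A} follows.

Finally, the formula shows that each element of $\mathcal I_n^{gen}(X,v)$ is the closure of a component of a product of fibre powers of $q$, indexed by a partition of $\{1,\dots,n\}$. There are finitely many such components. \qed

\subsection{Proof of Corollary \ref{corA}}
We first check that a non-periodic integral curve $\gamma$ in $M$ is Zariski-dense. Otherwise, its Zariski closure meets $M$ in a compact invariant semialgebraic set of dimension $1$ or $2$, which has finite length or finite area respectively. The first case is impossible because $\gamma$ has infinite length. In the second case, a small piece of the set is tangent to $v$ and to a vector field whose stable or unstable component does not vanish. The area of its images under the flow is unbounded, which is also impossible.

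So $\gamma$ defines a generic solution in the field of meromorphic germs at $t=0$. At most $d$ generic solutions have a given image under $q$, and (i) follows from Theorem \ref{A}.

For (ii), suppose that $q\gamma(t+t_i)=q\gamma(t+t_j)$ with $i\neq j$. Then the solutions $\gamma(t+n(t_i-t_j))$, for $n\in\mathbb Z$, all have the same image under $q$. Two of them must coincide, so $\gamma$ is periodic, a contradiction. Theorem \ref{A} now gives (ii).

The unitary geodesic equation of a surface as in the corollary satisfies the hypotheses of Theorem \ref{A}, by \cite{J2} and \cite[Section 4.4]{J3}. \qed

\end{document}
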